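\documentclass[11pt,a4paper,reqno]{article}
\usepackage{a4wide}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\PCSP}{PCSP}
\DeclareMathOperator{\Rk}{Rk}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bI}{\mathbf{I}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title{The limits of local consistency for promise CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a constraint satisfaction problem (CSP) with a finite template, three
properties are known to coincide: (1) some \emph{constant level} of the local
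consistency hierarchy solves the problem; (2) \emph{$(2,3)$-consistency} solves
it; (3) the template has weak near-unanimity polymorphisms of all arities. For
\emph{promise} CSPs, property (3) is too weak. It has been open what should
replace it, and whether the hierarchy collapses.

We answer both questions. If a constant level of local consistency solves
$\PCSP(\bA,\bB)$, then so do $(2,3)$-consistency and singleton arc consistency.
This happens precisely when an explicit finite structure, built from linear
orders on the subsets of $A$, maps homomorphically to $\bB$. Consequently,
bounded width is a decidable property of promise templates. Moreover, every
promise CSP of bounded width has a polynomial-time search algorithm and is
robustly solved by the basic SDP relaxation.

We prove the lower bound by passing locally consistent instances through a
gadget reduction that costs a constant factor in the level of the hierarchy. For
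CSPs, such instances come from linear equations. Here they are systems of
overlapping Boolean algebras, which we construct from the Hales-Jewett theorem
and finite groups without short coset cycles.
\end{abstract}

\section{Introduction}

\subsection{CSPs and local consistency}

In the constraint satisfaction problem $\CSP(\bA)$, one has to decide whether a
given relational structure maps homomorphically to a fixed finite structure
$\bA$. The most basic algorithm for this problem lists the partial solutions on
all sets of at most $k$ variables and repeatedly discards those that cannot be
extended. If this is a correct decision procedure for some constant $k$, then
the problem has \emph{bounded width}. Feder and Vardi~\cite{FV98} asked which
CSPs have this property, and showed that linear equations over a finite Abelian
group do not.

The answer is given by the \emph{bounded width condition} (BWC). It asks, for
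every arity $n\geq 3$, for a polymorphism that satisfies the weak near-unanimity
identities
\[
f(y,x,\dots,x)=f(x,y,x,\dots,x)=\dots=f(x,\dots,x,y).
\]
The following theorem combines work of Larose and Z\'adori~\cite{LZ07}, Barto
and Kozik~\cite{BK14}, Bulatov~\cite{Bul16}, Kozik, Krokhin, Valeriote, and
Willard~\cite{KKVW15}, Barto~\cite{Bar16}, and Kozik~\cite{Koz21}. (The
algorithms are defined in Section~\ref{sec:lower}.)

\begin{theorem}\label{thm:csp}
For a finite structure $\bA$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\CSP(\bA)$ has bounded width.
\item $\CSP(\bA)$ is solved by $(2,3)$-consistency.
\item $\CSP(\bA)$ is solved by singleton arc consistency.
\item The polymorphisms of $\bA$ satisfy the BWC.
\end{enumerate}
\end{theorem}

Thapper and \v{Z}ivn\'y~\cite{TZ17,TZ18} proved that the Sherali-Adams and
Lasserre hierarchies collapse in the same way, even for general-valued CSPs.
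Barto and Kozik~\cite{BK16} proved that every CSP of bounded width has a robust
approximation algorithm, which confirmed a conjecture of Guruswami and
Zhou~\cite{GZ12}.

\subsection{Promise CSPs}

A promise CSP is given by two finite structures $\bA$ and $\bB$ such that $\bA$
maps to $\bB$. The task is to distinguish instances that map to $\bA$ from
instances that do not even map to $\bB$. Approximate graph colouring is the
best-known example. The framework is due to Austrin, Guruswami, and
H{\aa}stad~\cite{AGH17} and to Brakensiek and Guruswami~\cite{BG21}, and its
algebraic theory to Barto, Bul\'in, Krokhin, and Opr\v{s}al~\cite{BBKO21}.

The proofs of Theorem~\ref{thm:csp} depend on composing polymorphisms, which is
impossible in the promise setting. In fact, the theorem itself fails. Atserias
and Dalmau~\cite{AD22} showed that bounded width implies weak near-unanimity
polymorphisms of all large arities, but that such polymorphisms do not imply
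bounded width. This left open which promise CSPs have bounded width, whether
higher levels of the hierarchy solve more of them than lower levels, and whether
bounded width can be recognised from the template at all. For the basic linear
programming relaxation, the affine integer relaxation, and their combination,
Larrauri~\cite{Lar25} proved that the corresponding recognition problem is
undecidable.

\subsection{Ranking condition}

Here is an informal description of the condition that replaces the BWC. A
\emph{ranking} on a set $D$ selects a non-empty subset of $D$ and orders all
subsets of it linearly. The order has to extend inclusion and has to be reversed
by complementation. One can think of it as comparing events by likelihood,
although it need not come from a probability distribution. Like a distribution,
a ranking on a set of tuples has marginals on the coordinates.

The rankings on $A$ are the elements of a finite structure $\Rk(\bA)$. A tuple of
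rankings belongs to a relation of $\Rk(\bA)$ if it is the tuple of marginals of a
ranking on the corresponding relation of $\bA$. The template $(\bA,\bB)$
satisfies the \emph{ranking condition} if $\Rk(\bA)$ maps homomorphically to
$\bB$.

\subsection{Contributions}

Our main result, Theorem~\ref{thm:main}, states that Theorem~\ref{thm:csp} holds
for all finite promise templates once the BWC is replaced by the ranking
condition. Thus the local consistency hierarchy collapses for promise CSPs. As
$\Rk(\bA)$ is finite, bounded width is decidable, and it gives a polynomial-time
algorithm for the search problem as well as the decision problem. We also deduce
the promise version of the Guruswami-Zhou conjecture: bounded width implies
robust solvability (Theorem~\ref{thm:robust}).

The plan of the proof resembles that of Thapper and \v{Z}ivn\'y~\cite{TZ18}. They
show that a language violating the algebraic condition can simulate, by gadgets,
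a problem that fools every constant level of the hierarchy. They then show that
local solutions pass through the gadgets at the price of a constant factor in
the level. Their source of hard instances is linear equations. We cannot use the
same source, because equations also fool the Sherali-Adams hierarchy, and that
hierarchy solves some promise CSPs of unbounded width~\cite{AD22}.

Most of this paper therefore constructs a new source. Its instances consist of
finite Boolean algebras that overlap in subalgebras. They are locally
consistent, and yet any finite colouring of them contains a copy of every
algebra on which the colours depend only on a prescribed labelling. The
difficulty is that the overlaps are nested, so the usual random instances of
large girth are not available. Two new tools deal with this. The first,
Lemma~\ref{lem:amalgam}, shows that local consistency survives any gluing that
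looks like a tree on small sets, provided that chains of implications are short.
The second, Lemma~\ref{lem:partite}, is a Ramsey construction that keeps these
chains short.

\subsection{Related work}

Arc consistency for promise CSPs was characterised in~\cite{BBKO21}. Each fixed
level of the consistency hierarchy has been described through tensors by Ciardo
and \v{Z}ivn\'y~\cite{CZ23} and through minions by Barto, Hadek, and
Zhuk~\cite{BHZ26}; see also Dalmau and Opr\v{s}al~\cite{DO24}. These descriptions
depend on the level. Width lower bounds for particular classes of templates
appear in~\cite{AD22,CZ24,CN25}. They are quantitatively stronger than ours,
which apply to every template of unbounded width.

The closest earlier result is due to Zhuk~\cite{Zhu25}. He used the Hales-Jewett
theorem and the finiteness of $\bB$ to characterise singleton arc consistency by
an infinite family of so-called palette totally symmetric polymorphisms. By
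Theorem~\ref{thm:main}, his condition characterises bounded width, and it is
equivalent to a finite one.

Robust algorithms for promise CSPs were introduced by Brakensiek, Guruswami, and
Sandeep~\cite{BGS25} and studied further in~\cite{BCGPZ26}. The algorithms in
those papers assume specific families of polymorphisms.

Several of our ingredients have earlier sources. The digraph of implications
between sets of values is a variant of the one behind the Prague instances of
Barto and Kozik~\cite{BK14,BK16}, and our SDP rounding adapts theirs. The partite
construction is due to Ne\v{s}et\v{r}il and R\"odl~\cite{NR89}. Running it over a
structure that is already Ramsey, in order to gain a further property, is a
device used by Hubi\v{c}ka and Ne\v{s}et\v{r}il~\cite{HN19}. Placing structures at
random on the edges of a hypergraph without short cycles goes back
to~\cite{NR78}. Our hypergraphs come from the groups of Otto~\cite{Ott12}. We use
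no structure theory of finite algebras, so the case $\bA=\bB$ is a combinatorial
proof of the equivalence of (i)--(iii) in Theorem~\ref{thm:csp}.

\section{Preliminaries}

\subsection{Promise CSPs}

We write $[n]$ for $\{1,\dots,n\}$ and $\pi_i$ for the projection of a tuple onto
its $i$th entry. All structures are finite and have a finite relational
signature. The domain of $\bA$ is $A$, and $\bA\to\bB$ means that there is a
homomorphism from $\bA$ to $\bB$.

\begin{definition}
A \emph{template} is a pair $(\bA,\bB)$ of structures of the same signature with
$\bA\to\bB$. An \emph{instance} is a structure $\bI$ of this signature. The
problem $\PCSP(\bA,\bB)$ is to accept $\bI$ if $\bI\to\bA$, and to reject it if
$\bI\not\to\bB$. Its \emph{search version} is to find a homomorphism from $\bI$
to $\bB$, given that $\bI\to\bA$.
\end{definition}

The elements of $\bI$ are called \emph{variables}. A tuple
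$(x_1,\dots,x_n)\in R^{\bI}$ is called a \emph{constraint} and is written
$R(x_1,\dots,x_n)$. Throughout, $r$ is the largest arity in the signature.

\subsection{Polymorphisms and rankings}

For a non-empty finite set $D$, a $D$-ary \emph{polymorphism} of $(\bA,\bB)$ is a
homomorphism $f\colon\bA^D\to\bB$. Its \emph{minor} under $\pi\colon D\to D'$ is
the $D'$-ary polymorphism $f^\pi(x)=f(x\circ\pi)$.

\begin{definition}
A \emph{ranking} on a finite set $D$ is a pair $\rho=(\Sigma,\prec)$, where
$\emptyset\neq\Sigma\subseteq D$ and $\prec$ is a strict linear order on the
subsets of $\Sigma$ such that
\[
S\subsetneq T\ \Longrightarrow\ S\prec T
\qquad\text{and}\qquad
S\prec T\ \Longrightarrow\ \Sigma\setminus T\prec\Sigma\setminus S .
\]
Its \emph{minor} under $\pi\colon D\to D'$ is the ranking
$\rho^\pi=(\pi(\Sigma),\prec')$ on $D'$, where $S\prec' T$ if and only if
$\pi^{-1}(S)\cap\Sigma\prec\pi^{-1}(T)\cap\Sigma$.
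\end{definition}

Note that $(\rho^\pi)^{\pi'}=\rho^{\pi'\circ\pi}$.

\begin{definition}
The structure $\Rk(\bA)$ has the rankings on $A$ as its elements. A symbol $R$ of
arity $n$ is interpreted as
\[
\{(\rho^{\pi_1},\dots,\rho^{\pi_n})\mid \rho\text{ is a ranking on }R^{\bA}\}.
\]
A template $(\bA,\bB)$ satisfies the \emph{ranking condition} if
$\Rk(\bA)\to\bB$.
\end{definition}

\begin{remark}\label{rem:minion}
In the terminology of~\cite{BBKO21}, the rankings form a minion and $\Rk(\bA)$ is
its free structure. The ranking condition is therefore a condition on
polymorphisms. It holds if and only if one can assign a $D$-ary polymorphism
$\xi(\rho)$ to every ranking $\rho$ on every $D$, so that
$\xi(\rho^\pi)=\xi(\rho)^\pi$. Indeed, a homomorphism $h\colon\Rk(\bA)\to\bB$
gives $\xi(\rho)(x)=h(\rho^x)$ for $x\colon D\to A$. Conversely, $\xi$ gives
$h(\rho)=\xi(\rho)(\mathrm{id}_A)$.
\end{remark}

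\begin{example}\label{ex:rank}
Positive weights on $\Sigma$ with distinct subset sums define a ranking, in which
sets are ordered by weight.
\begin{itemize}
\item Let $\bA$ have the single relation $\{(1,0,0),(0,1,0),(0,0,1)\}$. Give the
three tuples generic, almost equal weights. All three marginals satisfy
$\{1\}\prec\{0\}$, so they are equal. Thus $\Rk(\bA)$ contains a constant tuple,
and the ranking condition fails when $\bB$ is the not-all-equal relation.
\item Let $\bA=K_3$. Give the three edges the weights $1,2,4$ in both
directions, and perturb the six weights slightly and generically. Both marginals
are the ranking defined by the vertex weights $3,5,6$. Thus $\Rk(K_3)$ has a
loop, and the ranking condition fails for $(K_3,K_c)$ for all $c\geq3$.
\end{itemize}
Both problems were shown to have unbounded width in~\cite{AD22}.
\end{example}

\subsection{Systems and simulation}\label{sec:systems}

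We next define the objects that take the place of linear equations. Fix an
integer $m\geq1$. Let $\Lambda=\{\pm1,\dots,\pm m\}$ be the set of
\emph{labels}, and let $L=|\Lambda|$.

\begin{definition}
A \emph{type} is a Boolean algebra $t$ with least element $\bot$ and greatest
element $\top\neq\bot$, whose other elements form a set
$t^\circ\subseteq\Lambda$. We require, for all $a,b\in t^\circ$, that the
complement of $a$ is $-a$, and that $a<b$ as integers whenever $a$ lies strictly
below $b$ in $t$.
\end{definition}

There are finitely many types, and a subalgebra of a type is a type. The type
$\{\bot,\top\}$ is \emph{trivial}. The set of atoms of $t$ is denoted by
$\At(t)$.

\begin{definition}
A \emph{system} $X$ consists of a finite set $V(X)$ of \emph{vertices}, a
labelling $\tau\colon V(X)\to\Lambda$, and, for each type $t$, a set of
\emph{$t$-cells}. A $t$-cell is a map $e\colon t^\circ\to V(X)$ with
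$\tau(e(a))=a$ for all $a$. The restriction of a $t$-cell to a subalgebra $t'$
must be a $t'$-cell, and the empty map is always a cell of the trivial type.

A \emph{homomorphism} of systems is a map on vertices that preserves labels and
sends $t$-cells to $t$-cells, for every $t$.
\end{definition}

The type is regarded as part of a cell. We write $V(e)$ for the image of $e$, so
$|V(e)|\leq L$. Each atom $\sigma$ of $t$ defines a $\{0,1\}$-assignment to the
vertices of a $t$-cell $e$: the vertex $e(a)$ gets the value $1$ if and only if
$\sigma$ lies below $a$. An assignment whose domain contains $V(e)$
\emph{satisfies} $e$ if it extends one of these assignments. The atom is then
unique, and we say that it is \emph{selected} in $e$.

Every template simulates systems through the following form of the long code
gadget~\cite{BBKO21}.

\begin{definition}\label{def:gadget}
For a system $X$, the instance $\bI(X)$ has a variable $(e,f)$ for each type $t$,
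each $t$-cell $e$, and each injective map $f\colon\At(t)\to A$.

For an arbitrary map $f\colon\At(t)\to A$, let $t'$ be the subalgebra whose atoms
are the joins of the non-empty fibres of $f$. Then $[e,f]$ denotes the variable
formed by the restriction of $e$ to $t'$ and the injective map that $f$ induces
on $\At(t')$.

For each $t$-cell $e$, each $n$-ary symbol $R$, and each map
$g\colon\At(t)\to R^{\bA}$, the instance $\bI(X)$ has the constraint
$R([e,\pi_1\circ g],\dots,[e,\pi_n\circ g])$.
\end{definition}

A homomorphism $\varphi\colon X\to Y$ induces a homomorphism $\bI(X)\to\bI(Y)$,
namely $(e,f)\mapsto(\varphi\circ e,f)$.

\section{Lower Bounds on Local Consistency}\label{sec:lower}

We first define the hierarchy and two of its weakest variants. We then state our
results and reduce the main one to a statement about systems.

\subsection{Local Consistency Hierarchy}

\begin{definition}
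A \emph{$k$-strategy} for an instance $\bI$ assigns to each set $U$ of at most
$k$ variables a non-empty set $H(U)\subseteq A^U$, such that
\begin{enumerate}[(S1)]
\item every member of $H(U)$ satisfies, in $\bA$, all constraints whose
variables lie in $U$;
\item if $U\subseteq U'$ and $|U'|\leq k$, then $H(U)$ is the set of restrictions
to $U$ of the members of $H(U')$.
\end{enumerate}
$\PCSP(\bA,\bB)$ has \emph{width $k$} if every instance with a $k$-strategy maps
to $\bB$. It has \emph{bounded width} if it has width $k$ for some $k$.
\end{definition}

A $k$-strategy for a system is defined in the same way, with vertices, cells, and
$\{0,1\}$ in place of variables, constraints, and $A$. We need strategies in
which an implication between distinct vertices always increases the label.

\begin{definition}
Let $k\geq2$. A system is \emph{$k$-flexible} if it has a $k$-strategy $H$ such
that
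\begin{enumerate}[(F1)]
\item $H(\{v\})$ contains both assignments, for every vertex $v$;
\item if $u\neq v$ and $\tau(u)\geq\tau(v)$, then some $s\in H(\{u,v\})$ has
$s(u)=1$ and $s(v)=0$.
\end{enumerate}
\end{definition}

\subsection{Two Weak Forms of Consistency}

An \emph{arc-consistent reduction} of $\bI$ consists of a non-empty set
$D_x\subseteq A$ for each variable $x$ and a set $D_C\subseteq R^{\bA}$ for each
constraint $C=R(x_1,\dots,x_n)$, such that $\pi_i(D_C)=D_{x_i}$ for all
$i\in[n]$.

\begin{definition}
An instance is \emph{singleton arc consistent} if it has an arc-consistent
reduction $(D_z)$ with the following property. For every constraint $C$ and every
$\mathbf{a}\in D_C$, there is an arc-consistent reduction $(D'_z)$ with
$D'_C=\{\mathbf{a}\}$ and $D'_z\subseteq D_z$ for all $z$.
\end{definition}

Here a constraint is fixed to a tuple. Zhuk~\cite{Zhu25} proved that fixing a
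variable to a value gives an algorithm that solves the same finite templates.

\begin{definition}
An instance is \emph{$(2,3)$-consistent} if it has an arc-consistent reduction
$(D_z)$ and non-empty sets $H(U)\subseteq A^U$, for $|U|\leq3$, that
satisfy~(S2) and the following condition. For every constraint
$C=R(x_1,\dots,x_n)$ and all $i,j\in[n]$,
\[
\{(a_i,a_j)\mid\mathbf{a}\in D_C\}=\{(s(x_i),s(x_j))\mid s\in H(\{x_i,x_j\})\}.
\]
\end{definition}

This is the property tested by the $(2,3)$-minimality algorithm~\cite{Bar16}.
Both properties can be tested, and the witnessing sets found, in polynomial time
by propagation. We say that one of them \emph{solves} $\PCSP(\bA,\bB)$ if every
instance with that property maps to $\bB$.

\subsection{Main Results}

\begin{theorem}\label{thm:main}
For a template $(\bA,\bB)$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\PCSP(\bA,\bB)$ has bounded width.
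\item $\PCSP(\bA,\bB)$ is solved by $(2,3)$-consistency.
\item $\PCSP(\bA,\bB)$ is solved by singleton arc consistency.
\item $(\bA,\bB)$ satisfies the ranking condition.
\end{enumerate}
If these conditions hold, then $\PCSP(\bA,\bB)$ has width $\max\{3,r\}$.
\end{theorem}

The structure $\Rk(\bA)$ is finite and computable from $\bA$, which gives the
first consequence.

\begin{corollary}
It is decidable whether $\PCSP(\bA,\bB)$ has bounded width, given $\bA$ and
$\bB$.
\end{corollary}

\begin{corollary}
If $\PCSP(\bA,\bB)$ has bounded width, then its search version is solvable in
polynomial time.
\end{corollary}

\begin{proof}
An instance that maps to $\bA$ is $(2,3)$-consistent. Lemma~\ref{lem:round} below
computes a homomorphism from it to $\Rk(\bA)$. Compose this with a fixed
homomorphism from $\Rk(\bA)$ to $\bB$.
\end{proof}

The next corollary extends the necessary condition of~\cite{AD22} for bounded
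width from large arities to all arities.

\begin{corollary}
If $\PCSP(\bA,\bB)$ has bounded width, then the polymorphisms of $(\bA,\bB)$
satisfy the BWC.
\end{corollary}

\begin{proof}
For $n\geq3$, let $\rho$ be a ranking on $[n]$ given by generic, almost equal
weights. Every singleton precedes its complement. Hence the $n$ binary minors of
$\rho$ that separate one element from the rest are equal. The polymorphism
$\xi(\rho)$ of Remark~\ref{rem:minion} then satisfies the required identities.
\end{proof}

Our last consequence is proved in Section~\ref{sec:robust}.

\begin{theorem}\label{thm:robust}
Suppose that $\PCSP(\bA,\bB)$ has bounded width. Then every instance whose basic
SDP relaxation has value $1$ maps to $\bB$. Moreover, there is a randomised
polynomial-time algorithm with the following guarantee. Given a sufficiently
small $\varepsilon>0$ and an instance in which a $1-\varepsilon$ fraction of the
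constraints can be satisfied in $\bA$, it satisfies in $\bB$ an expected fraction
\[
1-O\!\left(\frac{\log\log(1/\varepsilon)}{\log(1/\varepsilon)}\right)
\]
of the constraints.
\end{theorem}

\begin{remark}
\hfill
\begin{enumerate}[(i)]
\item The lower bounds in~\cite{TZ18} are linear in the number of variables. Our
instances for level $k$ grow very quickly with $k$, and we do not know whether
failure of the ranking condition always forces linear width.
\item We do not prove a collapse of the Sherali-Adams or Lasserre hierarchy for
promise CSPs. Both solve problems of unbounded width~\cite{AD22}, so a different
condition would be needed.
\end{enumerate}
\end{remark}

\subsection{Proof of Theorem~\ref{thm:main}}

We start with the algorithmic direction.

\begin{lemma}\label{lem:round}
If $\bI$ is singleton arc consistent or $(2,3)$-consistent, then
$\bI\to\Rk(\bA)$, and a homomorphism can be found in polynomial time.
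\end{lemma}

\begin{proof}
Let $(D_z)$ be the witnessing reduction. Form a digraph whose nodes are the pairs
$(z,S)$, where $z$ is a variable or a constraint and $S\subseteq D_z$. There is
an arc from $(z,S)$ to $(z,T)$ whenever $S\subseteq T$. For each constraint
$C=R(x_1,\dots,x_n)$, each $i$, and each $S\subseteq D_{x_i}$, there are arcs in
both directions between $(x_i,S)$ and $(C,\pi_i^{-1}(S))$, where the preimage is
taken in $D_C$. Write $\Rightarrow$ for reachability. We claim that
\begin{equation}\label{eq:reflect}
(z,S)\Rightarrow(z,T)\quad\text{implies}\quad S\subseteq T .
\end{equation}
This is clear for a variable that occurs in no constraint. For other variables it
follows from the case of constraints, since $\pi_i(D_C)=D_{x_i}$. So let $z=C$.

Suppose first that $\bI$ is singleton arc consistent. For $\mathbf{a}\in S$, take
a reduction $(D'_z)$ with $D'_C=\{\mathbf{a}\}$. The set of nodes $(z,S')$ with
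$D'_z\subseteq S'$ is closed under following arcs, and it contains $(C,S)$. Hence
$\mathbf{a}\in T$.

Now suppose that $\bI$ is $(2,3)$-consistent. We show for variables $x,y$ that if
$(x,S)\Rightarrow(y,T)$, then every $s\in H(\{x,y\})$ with $s(x)\in S$ has
$s(y)\in T$. Use induction on the length of the path, the case of length zero
being trivial. Let $(y',T')$ be the previous variable node on the path, and
extend $s$ to a member of $H(\{x,y',y\})$. By induction, $s(y')\in T'$. If the
last step is an inclusion arc, we are done. Otherwise $y'$ and $y$ are the $i$th
and $j$th variables of a constraint $C'$, and
$\pi_i^{-1}(T')\subseteq\pi_j^{-1}(T)$ in $D_{C'}$. The pair $(s(y'),s(y))$ is a
projection of a tuple in $D_{C'}$, so $s(y)\in T$.

Consequently, if a path leaves the nodes of $C$ at $(C,\pi_i^{-1}(S_1))$ and next
returns to them at $(C,\pi_j^{-1}(S_2))$, then
$\pi_i^{-1}(S_1)\subseteq\pi_j^{-1}(S_2)$. This proves~\eqref{eq:reflect}.

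Complementation, $(z,S)\mapsto(z,D_z\setminus S)$, reverses all arcs. It induces
an order-reversing involution $p\mapsto\bar p$ on the poset of strongly connected
components, which has no fixed point by~\eqref{eq:reflect}. Number the components
by distinct positive integers $o(p)$ that increase along arcs, and put
\[
\nu(p)=2^{o(p)}-2^{o(\bar p)} .
\]
Then $\nu$ is injective and strictly increasing, and $\nu(\bar p)=-\nu(p)$.
By~\eqref{eq:reflect}, distinct subsets of $D_z$ lie in distinct components.
Ordering them by $\nu$ therefore gives a ranking $\rho_z=(D_z,\prec_z)$. The
nodes $(x_i,S)$ and $(C,\pi_i^{-1}(S))$ lie in the same component, so
$\rho_{x_i}=\rho_C^{\pi_i}$. Thus $x\mapsto\rho_x$ is a homomorphism to
$\Rk(\bA)$. The digraph has size linear in $\bI$, so all steps take polynomial
time.
\end{proof}

For the lower bound, we first pass strategies through the gadget. The following
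lemma is the counterpart of the reduction scheme in~\cite[Section~4]{TZ18}: a
local solution of the new instance is the image of a local solution on a slightly
larger part of the old one.

\begin{lemma}\label{lem:transfer}
If a system $X$ has a $(k+1)L$-strategy, then $\bI(X)$ has a $k$-strategy.
\end{lemma}

\begin{proof}
Let $H$ be the strategy for $X$. For a set $U$ of at most $k$ variables, let
$W_U$ be the union of the sets $V(e)$ over all $(e,f)\in U$. Each $s\in H(W_U)$
defines an assignment to $U$ that gives $(e,f)$ the value $f(\sigma)$, where
$\sigma$ is the atom selected by $s$ in $e$. Let $H'(U)$ be the set of these
assignments. Property~(S2) for $H'$ follows from~(S2) for $H$.

To check~(S1), consider a constraint that comes from a $t$-cell $e$ and a map
$g\colon\At(t)\to R^{\bA}$, and whose variables lie in $U$. Extend $s$ to a
member of $H(W_U\cup V(e))$, and let $\sigma$ be the atom selected in $e$. In a
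restriction of $e$, the selected atom is the one above $\sigma$. The variables of
the constraint thus receive the tuple $g(\sigma)\in R^{\bA}$.
\end{proof}

The technical core of the paper is the next theorem. Its proof occupies
Sections~\ref{sec:amalgam} and~\ref{sec:ramsey}.

\begin{theorem}\label{thm:step}
Let $k\geq2$ and $c\geq1$, let $t$ be a non-trivial type, and let $P$ be a
$64L^2k$-flexible system with at least one $t$-cell. Then there is a $k$-flexible
system $X$ with the following property. For every colouring of the $t$-cells of
$X$ with $c$ colours, some homomorphism $P\to X$ sends all $t$-cells of $P$ to
cells of one colour.
\end{theorem}

Let $P_0$ be the disjoint union, over all types $t$, of a single $t$-cell
together with its restrictions.

\begin{lemma}\label{lem:alltypes}
For all $k\geq2$ and $c\geq1$, there is a $k$-flexible system $X$ with the
following property. For every colouring of the cells of $X$ that uses at most $c$
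colours for each type, there is a homomorphism $\varphi\colon P_0\to X$ such that
the colour of $\varphi\circ e$ depends only on the type of $e$.
\end{lemma}

\begin{proof}
The restrictions of the global satisfying assignments of $P_0$ form a strategy of
any level. It clearly satisfies~(F1), and~(F2) for vertices in different
components. Suppose that $u\neq v$ lie in the component of type $t$ and
$\tau(u)\geq\tau(v)$. Then $\tau(u)$ is not below $\tau(v)$ in $t$, so some atom
is below $\tau(u)$ and not below $\tau(v)$. Hence $P_0$ is flexible at every
level.

Let $t_1,\dots,t_n$ be the non-trivial types. For $i=1,\dots,n$, apply
Theorem~\ref{thm:step} to $P_{i-1}$ and $t_i$ to obtain a
$(64L^2)^{n-i}k$-flexible system $P_i$. This is possible because $P_{i-1}$
receives a homomorphism from $P_0$, and so has a $t_i$-cell. Let $X=P_n$.

Given a colouring of $X$, choose a homomorphism $P_{n-1}\to P_n$ that is
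monochromatic on $t_n$-cells, and pull the colouring back to $P_{n-1}$. Continue
in this way down to $P_0$, and let $\varphi$ be the composition of the chosen
homomorphisms. The trivial type needs no attention, as it has only one cell.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:round} shows that (iv) implies (ii) and (iii).

Suppose that an instance has a $k$-strategy $H$ with $k\geq r$. Taking for $D_x$
and $D_C$ the values and tuples allowed by $H$ gives an arc-consistent reduction.
If $k\geq\max\{3,r\}$, it witnesses $(2,3)$-consistency. If $k\geq2r$, it
witnesses singleton arc consistency: for $D'_z$, take the values or tuples
allowed by those members of $H$ that extend the given tuple. So each of (ii) and
(iii) implies (i), and (ii) implies the final assertion.

It remains to prove that (i) implies (iv). Suppose that $\PCSP(\bA,\bB)$ has
width $k$. We use the label set $\{\pm1,\dots,\pm m\}$, where $m$ is chosen below
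and depends only on the template. Let $X$ be the $(k+1)L$-flexible system given
by Lemma~\ref{lem:alltypes} for $c=|B|^{|A|!}$. By Lemma~\ref{lem:transfer},
there is a homomorphism $h\colon\bI(X)\to\bB$.

Colour each $t$-cell $e$ by the function $f\mapsto h(e,f)$ on the injective maps
$f\colon\At(t)\to A$. There are at most $|A|!$ such maps, and hence at most $c$
colours. Lemma~\ref{lem:alltypes} now yields a homomorphism $\bI(P_0)\to\bB$
whose value on $(e,f)$ depends only on $f$ and the type $t$ of $e$. Denote this
value by $h_0(t,f)$.

Let $\rho=(\Sigma,\prec)$ be a ranking on a set $D$, and let $M\subseteq[m]$ have
size $2^{|\Sigma|-1}-1$. Consider the increasing bijection from the non-empty
proper subsets of $\Sigma$ onto $M\cup(-M)$. It turns complementation into
negation, since a finite chain has only one order-reversing permutation. It
therefore identifies the power set of $\Sigma$ with a type $t(\rho,M)$. Sending
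the atom that corresponds to $\{d\}$ to $d$ defines an injective map $f(\rho,M)$
from the atoms of this type to $D$.

For each ranking $\rho$ on $A$, the map $M\mapsto h_0(t(\rho,M),f(\rho,M))$
colours the subsets of $[m]$ of one fixed size with $|B|$ colours. Let $q$ be the
maximum of $|A|$ and the sizes of the relations of $\bA$. By Ramsey's theorem, if
$m$ is large enough in terms of the template, then some $M_0\subseteq[m]$ of size
$2^q$ is homogeneous for all of these colourings. Let $h_1(\rho)$ be the colour
of the subsets of $M_0$ in the colouring for $\rho$.

We check that $h_1\colon\Rk(\bA)\to\bB$ is a homomorphism. Let $\rho$ be a
ranking on an $n$-ary relation $R^{\bA}$. Choose $M\subseteq M_0$ of the
appropriate size and a cell $e$ of $P_0$ of type $t(\rho,M)$, and put
$g=f(\rho,M)$. By the definition of minors, the variable $[e,\pi_i\circ g]$
consists of a cell of type $t(\rho^{\pi_i},M_i)$ and the map
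$f(\rho^{\pi_i},M_i)$, for some $M_i\subseteq M$. Its value is thus
$h_1(\rho^{\pi_i})$. The constraint of $\bI(P_0)$ given by $e$ and $g$ shows that
$(h_1(\rho^{\pi_1}),\dots,h_1(\rho^{\pi_n}))\in R^{\bB}$.
\end{proof}

\section{An Amalgamation Scheme}\label{sec:amalgam}

This section provides the operations that preserve flexibility. The main one is
Lemma~\ref{lem:amalgam}. We begin with two simple facts. A map \emph{separates}
two vertices if it gives them different images.

\begin{lemma}\label{lem:pullback}
Suppose that $X$ has a non-empty family of homomorphisms to $k$-flexible systems,
and that any two distinct vertices are separated by a member of the family. Then
$X$ is $k$-flexible. In particular, subsystems of $k$-flexible systems are
$k$-flexible.
\end{lemma}

\begin{proof}
For a homomorphism $\varphi$ in the family, let $H_\varphi$ be the strategy of
its target. The sets $\{s\circ\varphi|_U\mid s\in H_\varphi(\varphi(U))\}$ form a
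$k$-strategy for $X$. It satisfies~(F1), and it satisfies~(F2) for the pairs
separated by $\varphi$. The union of these strategies is as required.
\end{proof}

\begin{lemma}\label{lem:meet}
Let $e$ and $e'$ be $t$-cells of a $2L$-flexible system. Then the labels $a$ with
$e(a)=e'(a)$, together with $\bot$ and $\top$, form a subalgebra of $t$.
\end{lemma}

\begin{proof}
Let $b\in t^\circ$ lie in the subalgebra generated by these labels. Every
$s\in H(V(e)\cup V(e'))$ defines two homomorphisms of Boolean algebras from $t$
to $\{0,1\}$, one through $e$ and one through $e'$. They agree on the generators,
so $s(e(b))=s(e'(b))$. By~(S2) and~(F2), we must have $e(b)=e'(b)$.
\end{proof}

\begin{lemma}\label{lem:amalgam}
Let $k\geq2$ and $N=8Lk$. Let $X$ be a system whose vertices and cells are those
of its subsystems $X_g$, $g\in J$, where $J$ is finite and non-empty. Write
$V_g=V(X_g)$. Suppose that the following hold:
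\begin{enumerate}[(a)]
\item each $X_g$ is $N$-flexible;
\item if $g\neq g'$, then $V_g\cap V_{g'}=V(e)$ for some cell $e$, possibly
empty, that belongs to both $X_g$ and $X_{g'}$;
\item for every set $W$ of at most $N$ vertices, there is a tree with node set
$J$ in which $\{g\mid w\in V_g\}$ is connected for each $w\in W$.
\end{enumerate}
Then $X$ is $k$-flexible.
\end{lemma}

\begin{proof}
Let $H_g$ be the strategy given by~(a), and let $K=3Lk$. An assignment to a set
$W$ with $|W|\leq2K$ is \emph{admissible} if its restriction to $W\cap V_g$ lies
in $H_g(W\cap V_g)$ for every $g$. Restrictions of admissible assignments are
admissible. Let $s\colon U\to\{0,1\}$ with $|U|\leq k$. A \emph{witness} against
$s$ is a set $W\supseteq U$ with $|W|\leq2K$ to which $s$ has no admissible
extension. We will show that the assignments without a witness form the required
strategy.

\medskip
\noindent
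{\bf Claim:} Suppose that there is a witness against $s$. Then:
\begin{enumerate}[(1)]
\item there is a witness against $s$ of size at most $K$;
\item $|U|\geq2$;
\item if $U=\{u,v\}$, $s(u)=1$, and $s(v)=0$, then $\tau(u)<\tau(v)$.
\end{enumerate}

\begin{proof}[Proof of Claim]
Let $W$ be a witness, and put $W_g=W\cap V_g$. Take the tree from~(c) and choose
any root. Allocate each $u\in U$ to one node $g$ with $u\in V_g$, and let $U_g$
be the set of vertices allocated to $g$.

Working up from the leaves, call a member of $H_g(W_g)$ \emph{good at $g$} if it
agrees with $s$ on $U_g$ and if, for each child $g'$ of $g$, it agrees on
$W_g\cap W_{g'}$ with some assignment that is good at $g'$. No assignment is good
at the root. Otherwise we could choose good assignments from the root downwards,
and by~(c) they would combine into an admissible extension of $s$ to $W$.

The key point is that the information sent along an edge of the tree is a single
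element of a Boolean algebra. Let $g$ be a node with parent $g^+$, and let $e_g$
be their common cell from~(b). Consider the atoms whose assignments to $V(e_g)$
agree on $W_g\cap W_{g^+}$ with some assignment that is good at $g$. Let $a_g$ be
the join of these atoms. Put $y_g=a_g$ if $a_g\in\{\bot,\top\}$, and
$y_g=e_g(a_g)$ otherwise. At the root, let $e_g$ be the empty cell and put
$y_g=\bot$.

We regard every assignment as giving the value $0$ to $\bot$ and $1$ to $\top$,
and we set $\tau(\bot)=-\infty$ and $\tau(\top)=\infty$. With these conventions,
(F1) and~(F2) give, for $y,y'\in V_g\cup\{\bot,\top\}$,
\begin{equation}\label{eq:up}
\text{if $H_g$ does not allow $y=1$ and $y'=0$, then $y=y'$ or
$\tau(y)<\tau(y')$.}
\end{equation}

Let $\mathcal{C}_g$ be the set of children $g'$ of $g$ with $y_{g'}\neq\top$. Let
$Z_g\subseteq V_g$ consist of $U_g$ and of the vertices among $y_g$ and $y_{g'}$,
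$g'\in\mathcal{C}_g$. We show that, whenever $|\mathcal{C}_g|\leq k$,
\begin{equation}\label{eq:rule}
\begin{gathered}
\text{if $b\in H_g(Z_g)$ agrees with $s$ on $U_g$}\\
\text{and $b(y_{g'})=1$ for all $g'\in\mathcal{C}_g$, then $b(y_g)=1$.}
\end{gathered}
\end{equation}
Extend $b$ within $H_g$ to the union of $W_g$, $V(e_g)$, and the sets $V(e_{g'})$
for $g'\in\mathcal{C}_g$. This union has size at most $2K+(k+1)L\leq N$. For
$g'\in\mathcal{C}_g$, the atom selected by $b$ in $e_{g'}$ lies below $a_{g'}$,
so $b$ agrees on $W_g\cap W_{g'}$ with an assignment that is good at $g'$. For
any other child $g'$, the restriction of $b$ to $W_g\cap W_{g'}$ extends within
$H_g$ to $V(e_{g'})$. The atom selected there lies below $a_{g'}=\top$, which
gives the same conclusion. Hence $b|_{W_g}$ is good at $g$. It follows that $g$
is not the root and that the atom selected by $b$ in $e_g$ lies below $a_g$. This
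proves~\eqref{eq:rule}.

Call a node \emph{live} if some vertex of $U$ is allocated to it or to one of its
descendants. By induction from the leaves, \eqref{eq:rule} and~(F1) show that
$y_g=\top$ at every node that is not live. A node has at most $k$ live children,
so~\eqref{eq:rule} holds at every node.

Call a live node $g$ \emph{plain} if $U_g=\emptyset$ and $g$ has exactly one live
child $g'$. For such a node, \eqref{eq:up} and~\eqref{eq:rule} give $y_{g'}=y_g$
or $\tau(y_{g'})<\tau(y_g)$. At most $2k$ live nodes are not plain. The live
nodes thus split into at most $2k$ upward paths, each of which starts at a node
that is not plain and continues through plain nodes. Along one path, at most $L$
distinct vertices occur as $y_g$.

Let $W'$ consist of $U$ and all vertices of the form $y_g$. Then
$|W'|\leq k+2kL\leq K$. By~\eqref{eq:rule} and induction from the leaves, an
admissible extension of $s$ to $W'$ would give the value $1$ to every $y_g$. This
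is impossible at the root. So $W'$ is a witness, which proves~(1).

The root is live, so $U\neq\emptyset$. If $U=\{u\}$, choose the root to be the
node to which $u$ is allocated. It is then the only live node,
and~\eqref{eq:rule} contradicts~(F1). This proves~(2).

For~(3), choose the root to be the node to which $v$ is allocated. The live nodes
form a path $g_0,\dots,g_n$, with $n\geq0$, from the node of $u$ to the root.
By~\eqref{eq:rule}, statement~\eqref{eq:up} applies to each consecutive pair in
the sequence $u,y_{g_0},\dots,y_{g_{n-1}},v$. Since $u\neq v$, we get
$\tau(u)<\tau(v)$.
\renewcommand{\qedsymbol}{$\blacksquare$}
\end{proof}

For $|U|\leq k$, let $H(U)$ be the set of assignments to $U$ against which there
is no witness. We verify the required properties.
\begin{itemize}
\item By~(2), the set $H(\emptyset)$ is non-empty and~(F1) holds. By~(3),
(F2) holds.
\item Members of $H(U)$ are admissible, and every cell belongs to some $X_g$.
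Hence~(S1) holds.
\item Let $s\in H(U')$ and $U\subseteq U'$. If there were a witness against
$s|_U$, then by~(1) there would be one, say $W$, of size at most $K$. But then
$W\cup U'$ would be a witness against $s$. So $s|_U\in H(U)$.
\item Let $s\in H(U)$ with $|U|<k$, and let $v\notin U$. If neither extension of
$s$ to $v$ were in $H(U\cup\{v\})$, then by~(1) they would have witnesses $W_0$
and $W_1$ of size at most $K$. But then $W_0\cup W_1$ would be a witness against
$s$.
\end{itemize}
The last two items give~(S2) and show that every $H(U)$ is non-empty.
\end{proof}

We apply Lemma~\ref{lem:amalgam} twice, first to systems that are glued along an
actual tree. Fix a type $t$. To \emph{glue} two systems along $t$-cells $e$ and
$e'$, take their disjoint union and identify $e(a)$ with $e'(a)$ for all
$a\in t^\circ$. The \emph{tree sums} of a system $P$ form the smallest class that
contains the copies of $P$ and is closed under disjoint union and under gluing
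along $t$-cells.

\begin{lemma}\label{lem:treesum}
Let $k\geq2$. If $P$ is $8Lk$-flexible, then every tree sum of $P$ is
$k$-flexible.
\end{lemma}

\begin{proof}
A tree sum is a union of copies of $P$. By induction on its construction, these
copies are the nodes of a tree with two properties. First, the copies that
contain a given vertex form a connected set. Second, adjacent copies intersect in
a common $t$-cell or not at all. This gives condition~(c) of
Lemma~\ref{lem:amalgam}.

If two distinct copies intersect, then their intersection is the intersection of
the $t$-cells $e_1,\dots,e_n$ on the path between them. Consecutive cells lie in
a common copy of $P$, so they agree on a subalgebra by Lemma~\ref{lem:meet}. The
intersection is therefore the vertex set of a common restriction of $e_1$ and
$e_n$. This gives condition~(b).
\end{proof}

\section{A Ramsey Construction}\label{sec:ramsey}

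In this section we prove Theorem~\ref{thm:step}. Fix $k$, $c$, $t$, and $P$ as in
its statement. We first find a system $Q$ with a Ramsey family of positions for
$P$, such that attaching $P$ at any \emph{one} position leaves the system
flexible. We then overlap many copies of $Q$ and attach $P$ to each copy at one
random position.

\subsection{Separated Arrangements}

A \emph{$t$-system} is a system whose labels all lie in $t^\circ$ and whose cells
are all restrictions of $t$-cells. Let $F$ be the $t$-system formed by all
vertices of $P$ with labels in $t^\circ$, the $t$-cells of $P$, and their
restrictions.

\begin{definition}
An \emph{arrangement} is a $t$-system $Q$ with a non-empty family of injective
homomorphisms $\lambda\colon F\to Q$, called \emph{placements}. A \emph{probe} of
$Q$ is a homomorphism $\varphi\colon Q\to Y$ to a tree sum $Y$ of $P$. The probe
is \emph{active} on $\lambda$ if $\varphi\circ\lambda$ extends to an injective
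homomorphism $P\to Y$. The arrangement is
\begin{itemize}
\item \emph{Ramsey} if, for every colouring of the $t$-cells of $Q$ with $c$
colours, some placement sends all $t$-cells of $F$ to cells of one colour;
\item \emph{separated} if, for every placement $\lambda$, any two distinct
vertices of $Q$ are separated by a probe that is active on $\lambda$.
\end{itemize}
\end{definition}

An arrangement has at least two vertices, since $t$ is non-trivial. So in a
separated arrangement, every placement has an active probe.

Let $Z$ be a $t$-system with a non-empty set $E$ of $t$-cells. The vertices of
the power $Z^n$ are the $n$-tuples of vertices of $Z$ with a common label, and
its $t$-cells are given by the words in $E^n$. A \emph{line} is a word
$\ell\in(E\cup\{*\})^n$ that contains at least one $*$ and at least one letter of
$E$. It defines an injective homomorphism $\ell\colon Z\to Z^n$ by
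\[
\ell(v)_j=\begin{cases}v&\text{if }\ell_j=*,\\
\ell_j(\tau(v))&\text{otherwise.}\end{cases}
\]
The Hales-Jewett theorem~\cite{HJ63} gives an $n\geq2$ such that, for every
colouring of $E^n$ with $c$ colours, some line sends all $t$-cells of $Z$ to
cells of one colour. (To make sure that the line contains a letter, apply the
usual statement to the words with a fixed last letter.) We call such a power
$Z^n$ a \emph{Hales-Jewett power}.

\begin{lemma}\label{lem:partite}
There is an arrangement that is both Ramsey and separated.
\end{lemma}

\begin{proof}
Let $G$ be a Hales-Jewett power of $F$, with its lines as placements. This
arrangement is Ramsey. The coordinate projections $G\to F\subseteq P$ are probes,
and they show that
\begin{enumerate}[(G1)]
\item any two distinct vertices of $G$ are separated by a probe;
\item every placement of $G$ has an active probe.
\end{enumerate}
However, one probe need not do both jobs. We repair this by a partite
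construction over $G$.

\medskip
\noindent
{\bf Construction.}
Let $\beta_1,\dots,\beta_q$ be the $t$-cells of $G$. We define arrangements
$Q_0,\dots,Q_q$, each with a homomorphism $p$ to $G$ such that $p\circ\lambda$ is
a placement of $G$ for every placement $\lambda$.

Let $Q_0$ be a disjoint union of copies of $F$, one for each placement of $G$.
These copies are the placements of $Q_0$, and $p$ maps each of them by the
corresponding placement of $G$. Every word lies on a line, so $Q_0$ has a
$t$-cell over each $\beta_i$. Each later arrangement contains a copy of $Q_0$
over $G$ and inherits this property.

To define $Q_i$, write $\beta=\beta_i$. Let $Z$ be the $t$-system formed by the
vertices $v$ of $Q_{i-1}$ with $p(v)\in V(\beta)$ and the $t$-cells $e$ with
$p\circ e=\beta$. Take a Hales-Jewett power $Z^n$. For each line $\ell$, attach a
fresh copy of $Q_{i-1}$ to $Z^n$ by identifying every vertex $v$ of $Z$ with
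$\ell(v)$. The result is $Q_i$. Let $\iota_\ell\colon Q_{i-1}\to Q_i$ be the
injective homomorphism onto the copy for $\ell$. The placements of $Q_i$ are the
maps $\iota_\ell\circ\lambda$, where $\lambda$ is a placement of $Q_{i-1}$.
Define $p$ on $Q_i$ by $p(x)=\beta(\tau(x))$ on $Z^n$ and by
$p\circ\iota_\ell=p$ on the copies.

\medskip
\noindent
{\bf $Q_q$ is Ramsey.}
Given a colouring of the $t$-cells of $Q_i$, the choice of $Z^n$ provides a line
$\ell$ such that $\iota_\ell$ sends all $t$-cells over $\beta_i$ to cells of one
colour. Apply this for $i=q,\dots,1$. We obtain a copy of $Q_0$ in $Q_q$ in which
the colour of a $t$-cell depends only on its image in $G$. This defines a
colouring of the $t$-cells of $G$, for which some placement of $G$ is
monochromatic. The corresponding copy of $F$ in $Q_0$ gives a monochromatic
placement of $Q_q$.

\medskip
\noindent
{\bf Each $Q_i$ is separated.}
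For $Q_0$, use its embedding in a disjoint union of copies of $P$. Now assume
that $Q_{i-1}$ is separated.

We build probes of $Q_i$ from the following data: a coordinate $j\in[n]$, a probe
$\varphi\colon Q_{i-1}\to Y$, and a probe $\psi_\ell\colon G\to Y_\ell$ for each
line $\ell$ with $\ell_j\neq*$. Glue each $Y_\ell$ to $Y$ along the $t$-cells
$\psi_\ell\circ\beta$ and $\varphi\circ\ell_j$. The result is a tree sum of $P$.
Define a map $\Phi$ from $Q_i$ to it by
\[
\Phi(x)=\varphi(x_j)\ \text{ for $x$ in }Z^n,
\qquad
\Phi\circ\iota_\ell=\begin{cases}\varphi&\text{if }\ell_j=*,\\
\psi_\ell\circ p&\text{otherwise.}\end{cases}
\]
These rules agree on identified vertices. Indeed, if $v$ is in $Z$ and
$\ell_j\neq*$, then
$\varphi(\ell_j(\tau(v)))=\psi_\ell(\beta(\tau(v)))=\psi_\ell(p(v))$. Hence
$\Phi$ is a probe of $Q_i$.

Fix a placement $\iota_{\ell^0}\circ\lambda$ of $Q_i$. We always take $\varphi$
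active on $\lambda$. If $\ell^0_j\neq*$, we also take $\psi_{\ell^0}$ active on
$p\circ\lambda$, which is possible by~(G2). Then $\Phi$ is active on
$\iota_{\ell^0}\circ\lambda$. We are still free to choose $j$, to choose
$\psi_\ell$ for $\ell\neq\ell^0$, and, by the induction hypothesis, to make
$\varphi$ separate any given pair of distinct vertices.

Say that a vertex is \emph{private} to $\ell$ if it has the form $\iota_\ell(w)$
with $w$ outside $Z$. Every vertex outside $Z^n$ is private to exactly one line.
Relative to $j$, call a vertex \emph{outer} if it is private to a line $\ell$
with $\ell_j\neq*$, and \emph{inner} otherwise. An inner vertex $x$ satisfies
$\Phi(x)=\varphi(\hat x)$, where $\hat x=x_j$ if $x$ is in $Z^n$, and $\hat x=w$
if $x=\iota_\ell(w)$ is private. In both cases $p(\hat x)=p(x)$.

An outer vertex $x$, private to $\ell$, has $p(x)\notin V(\beta)$. By~(G1), there
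is a choice of $\psi_\ell$ that separates $p(x)$ from $\beta(\tau(x))$. With this
choice, $\Phi(x)$ lies in $Y_\ell$ outside the glued cell, so $\Phi$ separates
$x$ from every vertex that is not private to $\ell$. We say that this choice
\emph{isolates} $x$.

Let $u\neq v$ be vertices of $Q_i$. There are four cases.
\begin{itemize}
\item Suppose that $p(u)\neq p(v)$. Choose $j$ with $\ell^0_j=*$, so that all the
probes $\psi_\ell$ can be chosen freely. If both vertices are inner, let
$\varphi$ separate $\hat u$ from $\hat v$. If both are outer and private to the
same line $\ell$, let $\psi_\ell$ separate $p(u)$ from $p(v)$. Otherwise, isolate
one of them that is outer.
\item Suppose that $p(u)=p(v)\in V(\beta)$. Then both vertices lie in $Z^n$.
Choose $j$ with $u_j\neq v_j$, and let $\varphi$ separate $u_j$ from $v_j$.
\item Suppose that $p(u)=p(v)\notin V(\beta)$ and that both vertices are private
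to the same line $\ell$. Choose $j$ with $\ell_j=*$. Then both are inner, and we
let $\varphi$ separate $\hat u$ from $\hat v$.
\item Suppose that $p(u)=p(v)\notin V(\beta)$ and that the vertices are private
to different lines. One of them, say $u$, is private to a line $\ell\neq\ell^0$.
Choose $j$ with $\ell_j\neq*$, and isolate $u$.
\end{itemize}
In each case $\Phi(u)\neq\Phi(v)$. So $Q_i$ is separated, and $Q_q$ is the
required arrangement.
\end{proof}

\subsection{Groups without Short Coset Cycles}

Let $\Gamma$ be a group generated by a set $E$. For $\alpha\subseteq E$, let
$\Gamma[\alpha]$ be the subgroup generated by $\alpha$. By a \emph{coset} we
always mean a set of the form $g\Gamma[\alpha]$. A \emph{coset cycle} of length
$n\geq2$ is a cyclic sequence $(g_i,\alpha_i)_{i\in\mathbb{Z}_n}$ such that, for
all $i$,
\[
g_{i+1}\in g_i\Gamma[\alpha_i]
\qquad\text{and}\qquad
g_i\Gamma[\alpha_{i-1}\cap\alpha_i]\cap
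g_{i+1}\Gamma[\alpha_i\cap\alpha_{i+1}]=\emptyset .
\]

\begin{theorem}[Otto~\cite{Ott12}]\label{thm:otto}
For every finite set $E$ and every $N$, there is a finite group that is generated
by the elements of $E$, as distinct involutions, and has no coset cycle of length
at most $N$.
\end{theorem}

The following consequences are known from the same work. We include a proof to
have them in the form that we need.

\begin{lemma}\label{lem:cosets}
Let $\Gamma$ be as in Theorem~\ref{thm:otto}, with $N\geq3$.
\begin{enumerate}[(1)]
\item $\Gamma[\alpha]\cap\Gamma[\alpha']=\Gamma[\alpha\cap\alpha']$ for all
$\alpha,\alpha'\subseteq E$.
\item For every family of at most $N$ cosets, there is a tree with node set
$\Gamma$ in which each of these cosets is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $g$ of $\Gamma[\alpha]\cap\Gamma[\alpha']$ outside
$\Gamma[\alpha\cap\alpha']$ would give the coset cycle $(1,\alpha),(g,\alpha')$.
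This proves~(1). In particular, a non-empty intersection of cosets is a coset.

Let $3\leq n\leq N$. There is no cyclic sequence of cosets
$(K_i)_{i\in\mathbb{Z}_n}$ in which any two consecutive cosets meet and no three
consecutive cosets have a common element. Indeed, by~(1), choosing
$g_i\in K_{i-1}\cap K_i$ would give a coset cycle.

The cases $n\geq4$ show that the intersection graph of the family is chordal. The
case $n=3$ shows that three pairwise intersecting cosets have a common element.
The same then holds for any number of pairwise intersecting cosets: intersect all
of them with the last one and use induction.

By~\cite{Gav74}, the maximal cliques of a chordal graph can be arranged in a tree
in which the cliques containing any given vertex form a connected set. Represent
each maximal clique by an element common to its cosets. By maximality, this
element lies in no other coset of the family. For each remaining $g\in\Gamma$,
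the cosets of the family that contain $g$ form a clique, and we attach $g$ as a
leaf to a maximal clique that contains it. This proves~(2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:step}}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Let $N=8Lk$, so that $P$ is $8LN$-flexible. Let $Q$ be the arrangement from
Lemma~\ref{lem:partite}. Let $\mathcal{F}$ be its set of placements and
$\mathcal{B}$ its set of $t$-cells.

For $\lambda\in\mathcal{F}$, let $Q^\lambda$ be obtained by attaching $P$ to $Q$,
identifying each vertex $v$ of $F$ with $\lambda(v)$. All these systems have the
same vertex set $V=V(Q)\sqcup(V(P)\setminus V(F))$ and the same set $\mathcal{B}$
of $t$-cells.

A probe that is active on $\lambda$ extends to a homomorphism from $Q^\lambda$ to
a tree sum of $P$, and this extension is injective on $P$. These homomorphisms
separate all pairs of distinct vertices. For two vertices of $Q$, this holds
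because $Q$ is separated. For two vertices of $P$, it holds by injectivity. A
vertex of $Q$ and a vertex of $P$ outside $F$ have different labels. By
Lemmas~\ref{lem:treesum} and~\ref{lem:pullback}, each $Q^\lambda$ is
$N$-flexible, and so is $Q$.

\medskip
\noindent
{\bf Construction.}
Choose an integer $d>|\mathcal{B}|\,|\mathcal{F}|\ln c$. Let $\Gamma$ be the group
given by Theorem~\ref{thm:otto} for $N$ and $E=\mathcal{B}\times[d]$. For
$v\in V$, put
\[
\alpha_v=\{(\beta,i)\in E\mid v\in V(\beta)\}.
\]
The vertices of $X$ are the pairs $(v,g\Gamma[\alpha_v])$ with $v\in V$ and
$g\in\Gamma$, and such a pair has the label of $v$. For each $g\in\Gamma$, choose
a placement $\lambda_g$. Let $X_g$ be the image of $Q^{\lambda_g}$ under the
injective map
\[
\kappa_g\colon v\mapsto(v,g\Gamma[\alpha_v]).
\]
The cells of $X$ are the cells of the systems $X_g$.

\medskip
\noindent
{\bf Flexibility.}
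We check the conditions of Lemma~\ref{lem:amalgam}, for any choice of the
placements. Condition~(a) was shown above. The indices $g'$ for which $X_{g'}$
contains the vertex $(v,g\Gamma[\alpha_v])$ are exactly the elements of the coset
$g\Gamma[\alpha_v]$. So condition~(c) follows from Lemma~\ref{lem:cosets}(2).

For condition~(b), let $g\neq g'$. By Lemma~\ref{lem:cosets}(1), there is a least
set $\alpha$ with $g^{-1}g'\in\Gamma[\alpha]$, and it is non-empty. We have
$\kappa_g(v)=\kappa_{g'}(v)$ if and only if $\alpha\subseteq\alpha_v$. This means
that $v$ lies in every $t$-cell $\beta$ that occurs in $\alpha$. By
Lemma~\ref{lem:meet}, these vertices $v$ form the vertex set of a cell $e$ of
$Q$. Then $\kappa_g\circ e=\kappa_{g'}\circ e$ is the required common cell. Hence
$X$ is $k$-flexible.

\medskip
\noindent
{\bf Colourings.}
The $t$-cells of $X$ are the maps $\kappa_g\circ\beta$ with $\beta\in\mathcal{B}$
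and $g\in\Gamma$. They do not depend on the chosen placements. The cell
$\kappa_g\circ\beta$ depends only on $\beta$ and the coset
$g\Gamma[\{\beta\}\times[d]]$, which has at least $d$ elements. So $X$ has at
most $|\mathcal{B}|\,|\Gamma|/d$ cells of type $t$.

Now choose the placements $\lambda_g$ independently and uniformly at random. Fix
a colouring of the $t$-cells of $X$. For each $g$, it pulls back along $\kappa_g$
to a colouring of $\mathcal{B}$. As $Q$ is Ramsey, $\lambda_g$ is monochromatic
for this colouring with probability at least $1/|\mathcal{F}|$. By the union
bound, the probability that some colouring makes no $\lambda_g$ monochromatic is
at most
\[
c^{|\mathcal{B}||\Gamma|/d}\left(1-\frac1{|\mathcal{F}|}\right)^{|\Gamma|}
\leq\exp\left(|\Gamma|\left(\frac{|\mathcal{B}|\ln c}{d}
-\frac1{|\mathcal{F}|}\right)\right)<1 .
\]
So we can fix the placements in such a way that every colouring makes some
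$\lambda_g$ monochromatic. The copy of $P$ in $X_g$ then gives the required
homomorphism.
\end{proof}

\section{Rounding the Basic SDP}\label{sec:robust}

By Theorem~\ref{thm:main}, it suffices to round an SDP solution to rankings. As
in~\cite{BK16}, we discard small probabilities at a random scale and use a random
projection to tell vectors apart.

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
We may assume that every variable occurs in a constraint. A solution to the basic
SDP has a vector $\mathbf{v}_{x,a}$ for each variable $x$ and each $a\in A$. It
also has a probability distribution $\mu_C$ on $A^n$ for each constraint
$C=R(x_1,\dots,x_n)$, such that
\[
\langle\mathbf{v}_{x_i,a},\mathbf{v}_{x_j,b}\rangle
=\mu_C\{\mathbf{a}\mid a_i=a,\ a_j=b\}
\qquad\text{for all }i,j\in[n]\text{ and }a,b\in A .
\]
Its value is the average of $\mu_C(R^{\bA})$. Compute a solution of value at
least $1-2\varepsilon$, and put $\mu_x(a)=\|\mathbf{v}_{x,a}\|^2$. All implied
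constants below depend only on $\bA$.

Let $J$ be the largest integer with $J^{4J}\leq\varepsilon^{-1/2}$. Then
$J=\Theta(\log(1/\varepsilon)/\log\log(1/\varepsilon))$, and we may assume that
$J$ is large. Choose $\ell\in[J]$ uniformly at random, and put
$\delta=J^{-4\ell}$ and $\eta=\delta J^{-4}$. Let $\Sigma_x$ and $\Sigma_C$ be
the sets of values and tuples of probability at least $\delta$ under $\mu_x$ and
$\mu_C$, respectively. These sets are non-empty.

Call $C$ \emph{clean} if $\mu_C(A^n\setminus R^{\bA})<\delta$ and no tuple has
probability in $[\eta,\delta)$. These intervals are disjoint for different
$\ell$. Together with Markov's inequality, this bounds the expected fraction of
constraints that are not clean by $O(1/J)+2\varepsilon J^{4J}=O(1/J)$. If $C$ is
clean, then $\Sigma_C\subseteq R^{\bA}$, the tuples outside $\Sigma_C$ have total
probability $O(\eta)$, and $\pi_i(\Sigma_C)=\Sigma_{x_i}$ for all $i$.

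Choose $\theta\in[0,1)$ uniformly and, independently, a standard Gaussian vector
$\mathbf{w}$. For $\Delta>0$, define
\[
[y]_\Delta=\sgn(y)\,\lfloor |y|/\Delta+\theta\rfloor .
\]
This function of $y$ is odd and non-decreasing. It separates $y$ from $y'$ with
probability at most $|y-y'|/\Delta$, and it always does so when
$|y-y'|\geq2\Delta$. For $S\subseteq\Sigma_x$, put
\begin{gather*}
b_x(S)=\mu_x(S)-\mu_x(\Sigma_x\setminus S),
\qquad
\mathbf{u}_x(S)=\sum_{a\in S}\mathbf{v}_{x,a}
-\sum_{a\in\Sigma_x\setminus S}\mathbf{v}_{x,a},\\
\nu_x(S)=\Bigl([b_x(S)]_{\delta/J},\
[\langle\mathbf{u}_x(S),\mathbf{w}\rangle]_{\sqrt\delta/J}\Bigr).
\end{gather*}
Order pairs lexicographically. Complementation changes the sign of $\nu_x$. A
strict inclusion increases $b_x$ by at least $2\delta$, and so it increases
$\nu_x$. Hence $\nu_x$ defines a ranking $\rho_x=(\Sigma_x,\prec_x)$ whenever it
is injective. Otherwise, let $\rho_x$ be any ranking on $A$.

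Fix a clean constraint $C$. For $T\subseteq\Sigma_C$, put
$b_C(T)=\mu_C(T)-\mu_C(\Sigma_C\setminus T)$. Let $S\subseteq\Sigma_{x_i}$ and
$S'\subseteq\Sigma_{x_j}$ have preimages $T$ and $T'$ in $\Sigma_C$. Then
$b_{x_i}(S)=b_C(T)+O(\eta)$, and likewise for $S'$. By the SDP constraints,
$\|\mathbf{u}_{x_i}(S)-\mathbf{u}_{x_j}(S')\|^2$ is $O(\eta)$ if $T=T'$, and is
at least $4\delta$ otherwise.

If $T=T'$, then $\nu_{x_i}(S)\neq\nu_{x_j}(S')$ has probability
$O(J\eta/\delta+J\sqrt{\eta/\delta})=O(1/J)$. If $T\neq T'$, then
$\nu_{x_i}(S)=\nu_{x_j}(S')$ requires a centred Gaussian of variance at least
$4\delta$ to have absolute value below $2\sqrt\delta/J$. This also has
probability $O(1/J)$. So, with probability $1-O(1/J)$, the maps $\nu_{x_i}$
induce a well-defined injective map $\nu_C$ on the family of all such preimages.

This family is closed under complementation. Extend $\nu_C$ to the remaining
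subsets of $\Sigma_C$ by $\nu_C(T)=([b_C(T)]_{\delta/J},y_T)$, where the $y_T$
are distinct non-integers with $y_{\Sigma_C\setminus T}=-y_T$. Then $\nu_C$ is
injective and changes sign under complementation. Its first coordinate at any $T$
is the rounding of a number within $O(\eta)$ of $b_C(T)$. A strict inclusion
increases $b_C$ by at least $2\delta$, and so it increases $\nu_C$. Thus $\nu_C$
defines a ranking on $R^{\bA}$ whose marginals are $\rho_{x_1},\dots,\rho_{x_n}$.

We conclude that $x\mapsto\rho_x$ satisfies an expected $1-O(1/J)$ fraction of
the constraints in $\Rk(\bA)$. Composing with a homomorphism $\Rk(\bA)\to\bB$
gives the algorithm. If the SDP solution has value $1$, then the analysis applies
to every large $J$. Taking $J$ so large that the expected number of violated
constraints is below one shows that the instance maps to $\bB$.
\end{proof}

\end{document}
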